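# O-minimal structures of arbitrarily fast growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathbb R_{\mathrm{an},\exp}$ remains o-minimal when expanded by any analytic solution of Abel's equation $A(e^x)=A(x)+1$ with positive derivative. Hence transexponential o-minimal structures exist. We prove o-minimality and model completeness for transfinite towers of such functions. It follows that every continuous function is eventually dominated by a function definable in some o-minimal expansion of the real field.

## 1. Introduction

"Definable" means definable with real parameters, and $f^{[k]}$ is the $k$-th iterate of $f$. An expansion of the real field is *exponentially bounded* if every definable unary function is eventually bounded by some $\exp^{[k]}$. It is a long-standing question whether every o-minimal expansion of the real field has this property; see [DM, Fu].

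**Previous results.** Rolin and Servi [RS] and Guénet [G] construct polynomially bounded o-minimal structures from quasianalytic classes. Guénet's setting covers the known examples and allows nowhere smooth definable functions. One can add the exponential [Wi, DMM, DS] and Pfaffian functions [S]. However, the Pfaffian closure of a polynomially bounded structure is still exponentially bounded [LMS].

Beyond exponential growth, Boshernitzan [Bo] constructed transexponential Hardy fields, and Padgett [P] constructed one closed under composition. Fu [Fu] reduced the o-minimality of $\mathbb R_{\mathrm{an},\exp}$ with Kneser's Abel function [Kn] to an unproved regularity hypothesis. To my knowledge, no o-minimal structure was known to exceed exponential bounds.

**New results.** Call a $C^\infty$ germ $\psi$ at $+\infty$ *log-like* if
$$\psi(x)\to+\infty,\qquad \psi'(x)=x^{-1+o(1)},\qquad \psi^{(j)}(x)\to0\quad(j\ge1).$$

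**Definition.** A *tower* of ordinal length $\theta\ge1$ is a sequence $(L_\alpha)_{\alpha<\theta}$ as follows. Each $L_\alpha$ is real analytic with positive derivative on a neighbourhood of a half-line $[a_\alpha,\infty)$. Writing $E_\alpha=L_\alpha^{-1}$, we require:

* (T0) $L_0=\log$;
* (T1) $L_{\alpha+1}(L_\alpha(x))=L_{\alpha+1}(x)-1$ for large $x$;
* (T2) if $\lambda$ is a limit ordinal and $\alpha<\lambda$, then $L_\lambda\circ E_\alpha$ is log-like.

Thus $E_0,E_1,E_2,\dots$ are exponentiation, tetration, pentation, and so on. Formal analogues appear in [BHK]. As symbols of a language, the $L_\alpha^{(j)}$ are set equal to $0$ outside $(a_\alpha,\infty)$.

Fix a polynomially bounded o-minimal expansion $\mathcal R$ of $\mathbb R_{\mathrm{an}}$, for example $\mathbb R_{\mathrm{an}}$ itself.

**Theorem A.** *For every tower, the structure $(\mathcal R,(L_\alpha)_{\alpha<\theta})$ is o-minimal. Every definable unary function is eventually bounded by some $E_\alpha^{[k]}$. The theory is model complete in the language with $<$, all $\mathcal R$-definable functions, $\exp$, $\log$ and all $L_\alpha^{(j)}$.*

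**Corollary B.** *Let $A:\mathbb R\to\mathbb R$ be analytic, with $A'>0$ and $A(e^x)=A(x)+1$. Then $(\mathbb R_{\mathrm{an},\exp},A)$ is o-minimal and not exponentially bounded. It defines the family of fractional iterates $A^{-1}(A(x)+t)$ of $\exp$.*

**Theorem C.** *Given at most $\aleph_1$ continuous functions $\mathbb R\to\mathbb R$, there is an o-minimal expansion of $\mathcal R$ in which each of them is eventually dominated by a definable analytic function.*

**Corollary D.** *The statement "there is a single o-minimal expansion of the real field in which every continuous function is eventually dominated by a definable function" is independent of ZFC, if ZFC is consistent.*

**Method.** Le Gal [LG] and Guénet [G] obtain o-minimality from independence of jets at real points, arranged by Baire category. We use jets at infinite points of a nonstandard model, where slow growth forces independence (§4). Hermite interpolation deals with points that are very close together. This yields a Schanuel-type inequality (§5), which prevents regular solutions of equations from escaping to infinity over a generic parameter. A back-and-forth argument then gives o-minimality (§7).

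Bounding regular solutions by a valuation inequality is Wilkie's strategy [Wi]. The predimension is in the style of Hrushovski and Zilber, and §6 adapts arguments of Ax [A] and Kirby [Ki]. Iterated logarithmic derivatives are familiar from the theory of Hardy fields; compare [Bo, P].

## 2. Towers

**Lemma 2.1.**

1. *A log-like germ is $x^{o(1)}$. Compositions of log-like germs are log-like.*
2. *If $L$ is log-like and $A$ is a smooth germ with $A'>0$ and $A\circ L=A-1$, then $A$ is log-like.*
3. *In a tower, all $L_\beta$ are log-like. For $\alpha<\beta$, the germ $L_\beta\circ E_\alpha$ is log-like, and $L_\beta\le L_\alpha^{[k]}$ eventually, for every $k$.*

*Proof.* (1) follows by integration and the chain rule.

(2) Clearly $A\to\infty$. For large $x_0$ and $x\ge x_0$ we have $L(x)\le\sqrt x$, $|\log L'(x)|\le2\log x$, and
$$\log A'(x)=\log L'(x)+\log A'(L(x)).$$
Choose $C\ge4$ with $|\log A'(x)|\le C\log x$ on $[L(x_0),x_0]$. This bound extends to all $x\ge x_0$, by induction on the number of applications of $L$ needed to reach that interval. So the last term in the display is $o(\log x)$, and $A'=x^{-1+o(1)}$.

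Put $m_n=\max_{1\le j\le n}|A^{(j)}|$. The chain rule gives $m_n(x)\le o(1)\,m_n(L(x))$. By the same induction $m_n$ is bounded, and therefore it tends to $0$.

(3) Induct on $\beta$. At a limit, use (T2) and $L_\beta=(L_\beta\circ\exp)\circ\log$. At a successor, use (2) and
$$L_{\beta+1}\circ E_\alpha=L_{\beta+1}\circ(L_\beta\circ E_\alpha)+1\qquad(\alpha\le\beta).$$
Finally, for $\alpha<\beta$ we eventually have $L_\beta\le L_{\alpha+1}=L_{\alpha+1}\circ L_\alpha^{[k]}+k\le L_\alpha^{[k]}$. ∎

**Proposition 2.2.** *A tower of successor length can be extended by one function. Given an increasing unbounded function $h$, a tower of countable limit length $\lambda$ can be extended by a function $L_\lambda$ with $L_\lambda\le h$ eventually.*

*Proof.* Suppose $L_\alpha$ is the last function. For large $b$, the quotient of $(b,\infty)$ by $x\sim E_\alpha(x)$ is a compact connected analytic $1$-manifold. It embeds analytically in a Euclidean space [M], so it has an analytic Riemannian metric of total length $1$. Take $L_{\alpha+1}$ to be arclength, pulled back to $(b,\infty)$.

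In the limit case, choose $\alpha_1<\alpha_2<\cdots$ cofinal in $\lambda$. Put $\ell_n=L_{\alpha_n}$ and $\psi_{k,n}=\ell_n\circ\ell_k^{-1}$. Choose $x_1<x_2<\cdots\to\infty$ successively so large that:

* $\ell_1,\dots,\ell_n$ are defined and at least $1$ on $[x_n,\infty)$, and $h(x_n)\ge2n+1$;
* $\ell_k(x_n)\ge\ell_k(x_{n-1})+1$ for $k<n$;
* for $k<n$, $1\le j\le n$ and $w\ge\ell_k(x_n)$,
$$\psi_{k,n}(w)\le w^{1/n},\qquad w^{-1-1/n}\le\psi_{k,n}'(w)\le w^{-1+1/n},\qquad|\psi_{k,n}^{(j)}(w)|\le1/n.$$

Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $s_n=\ell_n(x_n)$, $t_n=\ell_n(x_{n+2})$ and
$$\rho_n(w)=\chi'(w-s_n)+w^{-2}\chi(w-s_n)\bigl(1-\chi(w-t_n)\bigr).$$
For each $j\ge 0$, $\rho_n^{(j)}$ is bounded independently of $n$. Let $f_n(x)=\int_{s_n}^{\ell_n(x)}\rho_n$ for $x\ge x_n$, and $f_n(x)=0$ otherwise. Then $0\le f_n\le2$, $f_n\ge1$ beyond $x_{n+1}$, and $f_n$ is constant beyond $x_{n+3}$. Hence $f=\sum f_n$ is smooth, tends to infinity, and is eventually at most $h-1$.

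Fix $k$, and let $n>k+1$. On $[x_{n+1},x_{n+2}]$ only $f_{n-1},f_n,f_{n+1}$ vary, and $\rho_n\circ\ell_n\ge\ell_n^{-2}$. So at the corresponding points $w=\ell_k(x)$,
$$w^{-1-3/n}\le(f\circ\ell_k^{-1})'(w)\le Cw^{-1+1/(n-1)}.$$
Each higher derivative is $O(1/n)$ there, by the chain rule. Thus $f\circ\ell_k^{-1}$ is log-like.

Given positive numbers $\varepsilon_n$, Whitney's approximation theorem [Wh] gives an analytic $L_\lambda$ with $|(L_\lambda-f)^{(j)}|<\varepsilon_n$ on $[x_n,x_{n+1}]$ for $j\le n$. Take $\varepsilon_n\le1$ so small that
$$\bigl|((L_\lambda-f)\circ\ell_k^{-1})^{(j)}(w)\bigr|\le w^{-2}\quad\text{on }\ell_k([x_n,x_{n+1}]),\qquad j,k\le n.$$
Then $L_\lambda\le h$ eventually, and each $L_\lambda\circ\ell_k^{-1}$ is log-like. Cofinality and Lemma 2.1 give (T2). ∎

*Deduction of B, C and D from Theorem A.* For B, use the tower $(\log,A)$ and Lemma 2.1(3). On each half-line $(-\infty,a]$, the function $A(x)=A(e^x)-1$ is already definable in $\mathbb R_{\mathrm{an},\exp}$.

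For C, we may assume the given functions are increasing homeomorphisms $g_\lambda$, indexed by the countable limit ordinals. Build a tower of length $\omega_1$ with $L_\lambda\le g_\lambda^{-1}$ eventually. Then $E_\lambda\ge g_\lambda$ eventually.

The statement in D follows from C under the continuum hypothesis. On the other hand, it gives a cofinal chain in $\mathbb N^{\mathbb N}$ under eventual domination. Such a chain exists only if $\mathfrak b=\mathfrak d$, which fails in the Cohen model [Bl]. ∎

## 3. The induction

Fix a tower and put $\mathcal S_\alpha=(\mathcal R,(L_\beta)_{\beta<\alpha})$ for $1\le\alpha\le\theta$.

Let $\mathbf R$ be $\mathbb R$ equipped with *all* relations and functions, and let $M$ be any elementary extension of $\mathbf R$. Calculus is available in $M$ by transfer. An element is *infinite* if it exceeds every real. Orders of derivatives and of iterates are always standard integers.

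### Convex rings

Let $\mathcal S$ be an o-minimal expansion of the real field. A subset of $M$ is *$\mathcal S$-closed* if it is closed under all $\mathcal S$-definable functions; in particular it contains $\mathbb R$. This closure is a pregeometry, which gives the notions of $\mathcal S$-independence, basis and dimension.

A convex subring $O\supseteq\mathbb R$ of $M$, with maximal ideal $\mathfrak m$, is *$\mathcal S$-convex* if it is closed under all continuous $\mathcal S$-definable functions $\mathbb R\to\mathbb R$. For $\mathcal S$-closed $K$, a *section of $O$ in $K$* is a maximal $\mathcal S$-closed subset of $K\cap O$.

**Fact 3.1** ([DL, §2]). *Let $O$ be $\mathcal S$-convex. An $\mathcal S$-closed $F\subseteq K\cap O$ is a section if and only if $K\cap O=F\oplus(K\cap\mathfrak m)$. If $F$ is a section in $M$, the projection $\operatorname{st}:O\to F$ restricts to an $\mathcal S$-elementary embedding on each $\mathcal S$-closed subset of $O$.*

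Thus $\operatorname{st}(K\cap O)$ is $\mathcal S$-closed and isomorphic to every section of $O$ in $K$. Write $\dim_OK$ for its dimension. This number is nondecreasing in $O$ and at most $\dim K$.

### Classes and jets

For infinite $y$ and $1\le\alpha\le\theta$, define convex rings
$$O^+_\alpha(y)=\{x:|x|<E_\beta^{[k]}(y)\text{ for some }\beta<\alpha,\ k\in\mathbb N\},$$
$$O^-_\alpha(y)=\{x:|x|<L_\beta^{[k]}(y)\text{ for all }\beta<\alpha,\ k\in\mathbb N\}.$$
Both are closed under $E_\beta$ for $\beta<\alpha$. Let $\mathfrak m_\alpha(y)$ be the maximal ideal of $O^-_\alpha(y)$.

The *$\alpha$-class* of $y$ is the set of positive elements of $O^+_\alpha(y)\setminus O^-_\alpha(y)$. The $\alpha$-classes partition the infinite elements into convex sets, and the two rings depend only on the class. If $\alpha<\theta$, then $L_\alpha(y)\in O^-_\alpha(y)$ by Lemma 2.1.

**Lemma 3.2.** *Let $1\le\alpha<\beta<\theta$. If $y,y'$ lie in the same $\alpha$-class, then*
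$$|L_\beta(y')-L_\beta(y)|\le L_\alpha(y)^{-1/2}\in\mathfrak m_\beta(y).$$

*Proof.* We have $L_\gamma^{[k]}(y)\le y'\le E_\gamma^{[k]}(y)$ for some $\gamma<\alpha$ and some $k$. By (T1), $|L_{\gamma+1}(y')-L_{\gamma+1}(y)|\le k$. Since $L_\alpha\circ E_{\gamma+1}$ is log-like or the identity, also $|L_\alpha(y')-L_\alpha(y)|\le k$. Now apply the mean value theorem to $L_\beta\circ E_\alpha$. ∎

A *jet of order $N\ge0$ at $y$* is a tuple $(y,\varphi'(y),\dots,\varphi^{(N)}(y))\in M^{N+1}$, where $\varphi$ is a smooth function in the sense of $M$, for instance a polynomial. The value $\varphi(y)$ is not included.

For infinite $y$ and $1\le\alpha<\theta$, call the jet *$\alpha$-slow* if the numbers
$$p_j=(\varphi\circ E_\alpha)^{(j)}(L_\alpha(y)),\qquad1\le j\le N,$$
lie in $O^-_\alpha(y)$, and $p_1$ is a positive unit of this ring. There is no condition when $N=0$.

By the chain rule, $p_j$ is an integer polynomial in $1/L_\alpha'(y)$ and the numbers $\varphi^{(i)}(y),L_\alpha^{(i)}(y)$, $1\le i\le j$. Conversely, $\varphi^{(j)}(y)$ is an integer polynomial in the $p_i$ and $L_\alpha^{(i)}(y)$.

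An *$\alpha$-family* is a concatenation of $\alpha$-slow jets at points $y_1,\dots,y_m$ of one $\alpha$-class that are *separated*:
$$L_\alpha(y_i)-L_\alpha(y_{i'})\notin\mathbb Z+\mathfrak m_\alpha(y_1)\qquad(i\ne i').$$

**Lemma 3.3.**

1. *A $\beta$-slow jet is $\alpha$-slow for $1\le\alpha<\beta$.*
2. *The entries of an $\alpha$-family lie in $O^+_\alpha(y_1)$. Changing them by elements of the maximal ideal $\mathfrak m^+$ of that ring gives another $\alpha$-family.*

*Proof.* (1) Write $\varphi\circ E_\alpha=(\varphi\circ E_\beta)\circ\psi$ with $\psi=L_\beta\circ E_\alpha$. At $L_\alpha(y)$, the derivatives of $\psi$ are infinitesimal. The first exceeds $L_\alpha(y)^{-2}$, so it is a unit of $O^-_\alpha(y)$. Also $O^-_\beta(y)\subseteq O^-_\alpha(y)$. Apply the chain rule.

(2) The derivatives of $L_\alpha$ are infinitesimal at infinite points, and $1/L_\alpha'(y)\le y^2$. The polynomial formulas above show that the entries lie in $O^+_\alpha(y_1)$. They also show that the perturbation changes the $p_j$ only by elements of $\mathfrak m^+\subseteq\mathfrak m_\alpha(y_1)$. The same holds for the $L_\alpha(y_i)$, so separation is preserved. ∎

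We prove three statements by induction on $1\le\alpha\le\theta$. The third is asserted only for $\alpha<\theta$.

* $(\mathrm O_\alpha)$ $\mathcal S_\alpha$ is o-minimal, and model complete in the language of Theorem A.
* $(\mathrm G_\alpha)$ Every $\mathcal S_\alpha$-definable unary function is eventually bounded by some $E_\beta^{[k]}$ with $\beta<\alpha$.
* $(\mathrm I_\alpha)$ In every $M$, an $\alpha$-family at $y_1,\dots,y_m$ is $\mathcal S_\alpha$-independent over every $\mathcal S_\alpha$-closed $F\subseteq O^-_\alpha(y_1)$.

Note that $(\mathrm G_\alpha)$ makes the rings $O_\alpha^\pm(y)$ $\mathcal S_\alpha$-convex.

**The limit step.** For limit $\lambda$, $(\mathrm O_\lambda)$ and $(\mathrm G_\lambda)$ follow from the earlier stages, because a formula contains finitely many symbols. Two points of one $\lambda$-class lie in one $\alpha$-class for some $\alpha<\lambda$. By Lemma 3.2, a $\lambda$-family is therefore a single jet. By Lemma 3.3(1) and $(\mathrm I_\alpha)$, it is $\mathcal S_\alpha$-independent over $F$ for all $1\le\alpha<\lambda$. This gives $(\mathrm I_\lambda)$.

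## 4. The first stage

We use two known results.

* The structure $\mathcal S_1=(\mathcal R,\exp)$ is o-minimal and exponentially bounded. It has quantifier elimination and a universal axiomatization in the language with $<$, all $\mathcal R$-definable functions, $\exp$ and $\log$ ([DS, Theorem B]; see also [DMM, LMS]). This gives $(\mathrm O_1)$ and $(\mathrm G_1)$. It also shows that $\mathcal S_1$-closure is closure under these functions.
* Let $v$ be the valuation of $M$ whose ring is the convex hull of $\mathbb R$. Let $\Lambda\subseteq\mathbb R$ be the field of exponents of $\mathcal R$. If $F\subseteq K$ are $\mathcal R$-closed and $K$ has finite $\mathcal R$-dimension $n$ over $F$, their value groups satisfy $\dim_\Lambda(vK/vF)\le n$ [D, §5].

We now prove $(\mathrm I_1)$. Write $A=L_1$, and let $\xi$ be a $1$-family at $y_1,\dots,y_m$. By extending the jets, we may assume that all have the same order $N\ge1$. We must show that the $\mathcal S_1$-dimension $d$ of $\xi$ over $F$ is at least $m(N+1)$.

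**Step 1: one jet.** Consider one of the jets, at $y$. Put $\ell_k=\log^{[k]}y$, and let $V_k$ be the ring of elements bounded by a power of $\ell_k$. Let $Q\in O_1^-(y)[[h]]$ be the compositional inverse of $\sum_{j=1}^Np_jh^j/j!$. Using Taylor expansion, define formal series
$$e_k=E_1\bigl(A(y)-k+Q(h)\bigr),\qquad g_k=e_k'.$$
Then $e_k(0)=\ell_k$ and $e_k=\exp e_{k+1}$. Up to order $N$, the series $e_0$ inverts the given jet. So its coefficients up to that order generate the same field as the jet.

The Taylor coefficients of $A$ at $\ell_k$ lie in $V_k$, and $A'(\ell_k)$ is a positive unit of $V_k$. Hence $e_k\in V_k[[h]]$, and $g_k$ is a unit of this ring with $g_k(0)>0$. Moreover
$$e_k=\ell_k\exp(e_{k+1}-\ell_{k+1}),\qquad g_k=e_kg_{k+1}.\tag{1}$$
So each of $e_k,g_k$ is $\ell_k$ times a unit of $V_{k+1}[[h]]$. Writing $u^\dagger=u'/u$, it follows that $g_k^\dagger$ and $\log g_k$ lie in $V_{k+1}[[h]]$.

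Let $\mathfrak n$ be the set of series with infinitesimal coefficients. Write $u\sim\tilde u$ if $u/\tilde u\in1+\mathfrak n$. Since $\ell_{k+1}^{-1}V_{k+2}[[h]]\subseteq\mathfrak n$, equation (1) gives
$$\log g_k=e_{k+1}+\log g_{k+1}\sim e_{k+1},\qquad g_k^\dagger=g_{k+1}+g_{k+1}^\dagger\sim g_{k+1}.$$
If $u\sim g_k$, then $u^\dagger-g_k^\dagger\in\mathfrak n$, so $u^\dagger\sim g_{k+1}$. Therefore the series
$$u_1=g_k/e_k,\qquad u_2=u_1/\log g_k,\qquad u_{j+1}=u_j^\dagger\quad(j\ge2)$$
satisfy $u_j\sim g_{k+j}$.

Suppose a field $K$ contains the jet, $\log g_0(0)$ and $\ell_1,\dots,\ell_k$. Then it contains
$$\log g_k(0)=\log g_0(0)-\ell_1-\dots-\ell_k.$$
It contains the coefficients of $e_k$ up to order $N$, and those of $u_1$ and $\log g_k$ up to order $N-1$. Hence it contains those of $u_j$ up to order $N+1-j$, for $2\le j\le N+1$. Consequently
$$v(g_j(0))\in vK\qquad(0\le j\le k+N+1).\tag{2}$$

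**Step 2: independent valuations.** Restore the index $i$, and put $\gamma_{i,k}=v(g_{i,k}(0))$. By (1), $\gamma_{i,k}$ has the same archimedean class as $v(\ell_{i,k})=\gamma_{i,k}-\gamma_{i,k+1}$.

These archimedean classes are pairwise distinct. Indeed, suppose $z=\ell_{i,k}$ and $z'=\ell_{i',k'}$ are bounded by powers of each other. Then $\log\log z-\log\log z'$ is bounded by a real, so
$$|A(z)-A(z')|=|A(\log\log z)-A(\log\log z')|\le(\log\log z)^{-1/2}\in\mathfrak m_1(y_1).$$
Separation forces $i=i'$, and then $k=k'$.

Since $F\subseteq O_1^-(y_1)$, each of these classes dominates $vF$. So the $\gamma_{i,k}$ are $\Lambda$-linearly independent modulo $vF$. Let $\Sigma_k$ be the span of the $\gamma_{i,j}$ with $j\le k$, and let $\Sigma=\bigcup_k\Sigma_k$.

**Step 3: counting.** Let $K_0$ be the $\mathcal R$-closure of $F$ together with an $\mathcal S_1$-basis of $\xi$ over $F$. Consider chains $K_0\subset\dots\subset K_n$ in which $K_s$ is the $\mathcal R$-closure of $K_{s-1}\cup\{w_s,\log w_s\}$, where $w_s>0$ and exactly one of $w_s,\log w_s$ lies in $K_{s-1}$.

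The $v(w_s)$ are $\Lambda$-linearly independent modulo $vF$. Otherwise some $w=fw_s\prod_{t<s}w_t^{q_t}$, with $0<f\in F$ and $q_t\in\Lambda$, has valuation zero. Then $w$ and $\log w$ are $\mathcal R$-interdefinable, although exactly one of them lies in $K_{s-1}$. Putting $\Delta=vF+\sum_s\Lambda v(w_s)$, the valuation inequality therefore gives
$$\dim_\Lambda(vK_n/\Delta)\le d.\tag{3}$$

Choose a chain whose last field contains $\xi$. Since $\Sigma\cap vF=0$, the space $\Delta\cap\Sigma$ is finite dimensional. So it lies in some $\Sigma_k$. Prolong the chain by adjoining, whenever they are missing, the logarithms $\log g_{i,0}(0)$ and $\ell_{i,1},\dots,\ell_{i,k}$.

The space $\Delta'$ of the new chain lies in $\Delta+\Sigma_k$, so $\Delta'\cap\Sigma\subseteq\Sigma_k$. By (2), the value group of the last field contains $\Sigma_{k+N+1}$. Applying (3) to the new chain gives
$$d\ge\dim_\Lambda(\Sigma_{k+N+1}/\Sigma_k)=m(N+1).$$
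This proves $(\mathrm I_1)$. ∎

## 5. A Schanuel-type inequality

For the rest of the proof, fix $1\le\alpha<\theta$ and assume $(\mathrm O_\alpha)$, $(\mathrm G_\alpha)$ and $(\mathrm I_\alpha)$. Write $\mathcal S=\mathcal S_\alpha$, $L=L_\alpha$ and $E=E_\alpha$. The dimension of a field means its $\mathcal S$-dimension.

If $\alpha=\beta+1$, the *orbit* of an infinite $y$ is $\{L_\beta^{[k]}(y):k\in\mathbb Z\}$. If $\alpha$ is a limit, the orbit is $\{y\}$. In the successor case, put $g=L_\beta^{[k]}$ and differentiate $L=L\circ g+k$. For large $x$ we get
$$L^{(j)}(x)=\sum_{i\le j}b_{ji}(x)L^{(i)}(g(x))+\text{constant},\tag{4}$$
with smooth $\mathcal S$-definable $b_{ji}$ and $b_{jj}\neq0$.

A *configuration* $B=(K,\nu)$ consists of a finite-dimensional $\mathcal S$-closed $K\subseteq M$ and a finitely supported function $\nu$ from orbits to $\mathbb N$, such that
$$y,\ L(y),\dots,L^{(\nu(y)-1)}(y)\in K\quad\text{whenever }\nu(y)>0.$$
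By (4), this condition does not depend on the representative $y$ of the orbit. Orbits with $\nu>0$, and their points, are *marked*. Define
$$\delta(B)=\dim K-\sum_{\text{orbits }o}\nu(o).$$

For an $\alpha$-class $C$ with rings $O^\pm$, let $\nu(C)$ be the sum of $\nu$ over the orbits in $C$, and put
$$w_C(K)=\dim_{O^+}K-\dim_{O^-}K.$$
Monotonicity of $\dim_OK$ gives $\sum_Cw_C(K)\le\dim K$.

**Lemma 5.1.** *If $K$ contains an $\alpha$-family with $n$ entries, at points of $C$, then $w_C(K)\ge n$.*

*Proof.* Take sections $F^-\subseteq F^+$ of $O^-$ and $O^+$ in $K$. Replace the entries of the family by their representatives in $F^+$. By Lemma 3.3(2) and $(\mathrm I_\alpha)$, these are independent over $F^-$. ∎

In particular, $w_C(K)\ge1$ whenever $K$ meets $C$. So $K$ meets only finitely many $\alpha$-classes.

We need the usual estimate for Hermite interpolation. Let $z_1,\dots,z_s$ be distinct points of an interval $I$ of length $\eta\le1$, with positive multiplicities $\nu_i$ of sum $N+1$. Let $H$ be the polynomial of degree at most $N$ with $H^{(j)}(z_i)=\psi^{(j)}(z_i)$ for $j<\nu_i$. Its coefficients lie in the field generated by the nodes and these values, and
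$$\sup_I|H^{(j)}-\psi^{(j)}|\le\eta\,\sup_I|\psi^{(N+1)}|\qquad(0\le j\le N).\tag{5}$$
Indeed, each $(H-\psi)^{(j)}$ with $j\le N$ has a zero in $I$ by Rolle's theorem, and one integrates down from order $N+1$.

**Lemma 5.2.** *For every configuration and every $\alpha$-class $C$, we have $w_C(K)\ge\nu(C)$.*

*Proof.* Partition the marked orbits in $C$ into blocks according to the value of $L$ modulo $\mathbb Z+\mathfrak m_\alpha$. In one block, choose representatives $y_1,\dots,y_s$ with $L(y_i)-L(y_1)\in\mathfrak m_\alpha$. This is possible by (T1) in the successor case and by Lemma 3.2 in the limit case. Put $N+1=\sum_i\nu(y_i)$.

Points from different blocks are separated. By Lemma 5.1, it suffices to find in $K$ an $\alpha$-slow jet of order $N$ at $y_1$.

We first find an increasing $\mathcal S$-definable germ $g$ such that $\psi=L\circ g^{-1}$ is log-like and the points $z_i=g(y_i)$ satisfy
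$$|z_i-z_1|<z_1^{-n}\quad\text{for all }n\in\mathbb N.\tag{6}$$

* If $\alpha=\beta+1$, choose $k$ with $|L(y_i)-L(y_1)|\le1/L_\beta^{[k]}(y_1)$ for all $i$, and put $g=L_\beta^{[k+1]}$. Then $L(z_i)-L(z_1)=L(y_i)-L(y_1)$ is smaller in absolute value than every $z_1^{-n}$. Since $L$ is increasing and $L'>z_1^{-2}$ on $[z_1-1,z_1+1]$, (6) follows.
* If $\alpha$ is a limit, choose $\beta<\alpha$ such that the $y_i$ lie in one $\beta$-class, and put $g=L_{\beta+1}$. Then (6) follows from Lemma 3.2, because $L_\beta(y_1)$ exceeds every power of $z_1$.

By the chain rule, $\psi^{(j)}(z_i)\in K$ for $j<\nu(y_i)$. Let $H\in K[X]$ interpolate these data. The jet of order $N$ of $H\circ g$ at $y_1$ lies in $K$. Its numbers $p_j$ are the derivatives of $H\circ\psi^{-1}$ at $\psi(z_1)$.

These are integer polynomials in $1/\psi'(z_1)$ and the $H^{(i)}(z_1),\psi^{(i)}(z_1)$ with $1\le i\le N$. By (5) and (6), each $|H^{(i)}(z_1)-\psi^{(i)}(z_1)|$ is smaller than every $z_1^{-n}$. All arguments of the polynomials are bounded by $z_1^2$. Replacing $H$ by $\psi$ would give $(p_1,\dots,p_N)=(1,0,\dots,0)$. So the actual $p_j$ differ from these values by infinitesimals, and the jet is $\alpha$-slow. ∎

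**Proposition 5.3.** *Let $O$ be an $\mathcal S$-convex ring closed under $E$. Let $F$ be a section of $O$ in $M$ that is closed under all $L^{(j)}$. For each configuration $B=(K,\nu)$ there is a configuration $\bar B=(\operatorname{st}(K\cap O),\bar\nu)$ with*
$$\delta(B)\ \ge\ \delta(\bar B)+\sum_{C\cap O=\varnothing}\bigl(w_C(K)-\nu(C)\bigr).\tag{7}$$
*The sum is over $\alpha$-classes and has nonnegative terms. It is at least the number of $(\alpha+1)$-classes outside $O$ that meet $K$.*

*Proof.* If $y\in O$ is infinite, so is $\operatorname{st}y$. When $\alpha=\beta+1$, the mean value theorem gives $\operatorname{st}L_\beta(y)=L_\beta(\operatorname{st}y)$. Thus $\operatorname{st}$ maps each orbit in $O$ onto an orbit in $F$. Let $\bar\nu(o)$ be the sum of $\nu$ over the orbits in $O$ that map to $o$.

To check that $\bar B$ is a configuration, take the marked orbits mapping to the orbit of $\bar y$. Choose representatives $y_1,\dots,y_s$ with $\operatorname{st}y_i=\bar y$. Let $H\in K[X]$ interpolate $L$ at these points, with multiplicities $\nu(y_i)$. By (5) and the mean value theorem,
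$$H^{(j)}(y_1)\equiv L^{(j)}(y_1)\equiv L^{(j)}(\bar y)\pmod{\mathfrak m}\qquad(j<\bar\nu(\bar y)).$$
The last element lies in $F$, so it lies in $\operatorname{st}(K\cap O)$, as required.

Inequality (7) now follows from
$$\dim K\ge\dim_OK+\sum_{C\cap O=\varnothing}w_C(K).$$
Its terms are nonnegative by Lemma 5.2.

Finally, inside an $(\alpha+1)$-class that meets $K$, let $C$ be the lowest $\alpha$-class that meets $K$. If $y\in C$ were marked, then $L(y)\in K$ would lie in a lower $\alpha$-class of the same $(\alpha+1)$-class. So $\nu(C)=0$, whereas $w_C(K)\ge1$. ∎

Taking for $O$ the convex hull of $\mathbb R$, with $F=\mathbb R$, gives:

**Corollary 5.4.** *$\delta(B)$ is at least the number of $(\alpha+1)$-classes meeting $K$. In particular $\delta(B)\ge0$, and $\delta(B)\ge1$ unless $K=\mathbb R$.*

## 6. Differentials and regular solutions

A *derivation* is a map $X:M\to M$ such that $X\varphi(a)=\sum_i\partial_i\varphi(a)\,Xa_i$ whenever $\varphi$ is $\mathcal S$-definable and $C^1$ near $a$. Every map from an $\mathcal S$-basis of $M$ to $M$ extends uniquely to a derivation, and derivations are closed under commutators [FK, §2]. Both facts follow from the chain rule, since definable functions are $C^2$ near independent tuples.

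Let $dx$ be the functional $X\mapsto Xx$. Let $\Omega(a)$ be the $M$-span of the differentials of a set or tuple $a$. For $\mathcal S$-closed $K$, the differentials of a basis of $K$ form a basis of $\Omega(K)$. Every linear functional on $\Omega(M)$ is evaluation at a derivation.

For $y>a_\alpha$, put
$$\omega_{y,j}=d\bigl(L^{(j)}(y)\bigr)-L^{(j+1)}(y)\,dy.$$
These forms vanish unless $y$ is infinite, because $\mathcal S$ expands $\mathbb R_{\mathrm{an}}$. Differentiating (4) gives $\omega_{y,j}=\sum_{i\le j}b_{ji}(y)\,\omega_{g(y),i}$. So the span of the $\omega_{y,j}$ with $j<n$ depends only on the orbit of $y$.

Fix one representative of each orbit. Let $W$ be the span of all $\omega_{y,j}$. For a finite set $Y$ of representatives, let $W_Y$ be the span of those with $y\in Y$.

**Lemma 6.1.** *Let $a$ be a finite tuple. Suppose a finite sum $\sum c_{y,j}\omega_{y,j}$, over orbit representatives, lies in $\Omega(a)$. Let $Y$ be the set of $y$ with some $c_{y,j}\neq0$. Then $dy\in\Omega(a)+W_Y$ for every $y\in Y$.*

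*Proof.* Call a finitely supported family $(c_{y,j})_{y\in Y,\,j\ge0}$ a *relation* if $\sum c_{y,j}\omega_{y,j}\in\Omega(a)$.

By Corollary 5.4, the points of $Y$ and their values $L^{(j)}(y)$, $j<r$, have $\mathcal S$-dimension at least $r|Y|$. So the $r|Y|$ forms $\omega_{y,j}$ with $j<r$ have rank at least $r|Y|-|Y|-|a|$ modulo $\Omega(a)$. This holds for all $r$. Hence the space of relations has dimension at most $|Y|+|a|$, and only boundedly many indices $j$ occur in relations.

Let $D$ be a derivation annihilating $\Omega(a)+W_Y$. For $y\in Y$ put $u_j=L^{(j)}(y)$, so that $Du_j=u_{j+1}Dy$. For any derivation $X$,
$$\begin{aligned}D(\omega_{y,j}(X))-\omega_{y,j}([D,X])&=XDu_j-(Du_{j+1})Xy-u_{j+1}XDy\\&=(Dy)\,\omega_{y,j+1}(X).\end{aligned}$$
Similarly, $D(da_i(X))-da_i([D,X])=0$.

Take a relation $\sum c_{y,j}\omega_{y,j}=\sum b_i\,da_i$. Evaluate it at $X$, apply $D$, and subtract its value at $[D,X]$. We obtain another relation:
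$$\sum\bigl((Dc_{y,j})\,\omega_{y,j}+c_{y,j}(Dy)\,\omega_{y,j+1}\bigr)=\sum(Db_i)\,da_i.$$
Given $y\in Y$, start from a relation with $c_{y,j}\ne0$ for the largest possible $j$. Maximality forces $Dy=0$. As $D$ was arbitrary, the lemma follows by duality. ∎

A *system* is a map
$$G(p,x)=\Phi\bigl(p,x,L^{(j_1)}(x_{i_1}),\dots,L^{(j_s)}(x_{i_s})\bigr),\qquad x=(x_1,\dots,x_n).$$
Here $\Phi$ is an $\mathcal S$-definable $C^1$ map to $\mathbb R^n$, whose domain is open and satisfies $x_{i_k}>a_\alpha$ for all $k$. A *regular solution over $p$* is an $x$ with $G(p,x)=0$ and $\det\partial_xG(p,x)\ne0$.

Define a pregeometry on $M$ by
$$\operatorname{cl}(a)=\{b:db\in\Omega(a)+W\},$$
and let $\operatorname{rk}$ be its rank. Its closed sets are $\mathcal S$-closed and closed under all $L^{(j)}$.

**Proposition 6.2.** *Let $a,b$ be finite tuples.*

1. *$\operatorname{rk}(a)$ is the minimum of $\delta(K,\nu)$ over configurations with $a\subseteq K$. In particular $\operatorname{cl}(\varnothing)=\mathbb R$.*
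2. *We have $b\subseteq\operatorname{cl}(a)$ if and only if $b$ is a subtuple of a regular solution over $a$ of some system.*

*Proof.* First, the forms $\omega_{y,j}$ at orbit representatives are linearly independent. Otherwise Lemma 6.1 gives a nonempty $Y$ with $\Omega(Y)\subseteq W_Y$. For large $r$, consider the configuration generated by $Y$ and the values $L^{(j)}(y)$, $j<r$, with $\nu=r$ on $Y$. Its space $\Omega(K)$ is spanned by the $r|Y|$ forms $\omega_{y,j}$ with $j<r$. So $\delta\le0$, contradicting Corollary 5.4.

For any configuration, the forms $\omega_{y,j}$ with $j<\nu(y)$ lie in $\Omega(K)\cap W$. Their independence gives $\operatorname{rk}(K)\le\delta(K,\nu)$.

Now let $b\subseteq\operatorname{cl}(a)$. Express each $db_i$, modulo $\Omega(a)$, as a combination of forms $\omega_{y,j}$. Let $Y$ consist of the representatives that occur. Lemma 6.1, applied with the tuple $(a,b)$, gives
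$$\Omega(Y)\subseteq\Omega(a,b)+W_Y=\Omega(a)+W_Y.$$
Let $x$ list $b$, $Y$ and the values $u_{y,j}=L^{(j)}(y)$ for $y\in Y$, $j<r$. Let $K$ be the $\mathcal S$-closure of $(a,x)$, with $\nu=r$ on $Y$. For large $r$,
$$\Omega(K)=\Omega(a)+\operatorname{span}\{\omega_{y,j}:y\in Y,\ j<r\}.\tag{8}$$
Thus $\delta(K,\nu)\le|a|$. Applying this with $a$ a $\operatorname{cl}$-basis of a given tuple $b$ proves the formula in (1). Corollary 5.4 then gives $\operatorname{cl}(\varnothing)=\mathbb R$.

For (2), choose an $\mathcal S$-basis $a'$ of $a$, and extend it by a subtuple $x'$ of $x$ to a basis of $K$. The other coordinates satisfy $x''=\varphi(a',x')$, with $\varphi$ definable in $\mathcal S$ and $C^1$ near $(a',x')$. By (8), we can choose $|x'|$ of the forms $\omega_{y,j}$ that make a basis of $\Omega(K)/\Omega(a)$. Consider the square system
$$x''-\varphi(a',x')=0,\qquad u_{y,j}-L^{(j)}(y)=0\quad\text{for the chosen }(y,j).$$
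After eliminating $x''$, its Jacobian is the matrix of the chosen forms in the basis $dx'$. So $x$ is a regular solution. The converse in (2) follows by applying $d$ to $G(a,x)=0$ modulo $W$. ∎

## 7. The successor step

Let $\mathcal L$ be the language with $<$, all $\mathcal S$-definable functions and all $L^{(j)}$. It has cardinality $\mathfrak c=2^{\aleph_0}$, since $\mathcal S$-definable functions are Borel.

Let $Z$ range over pairs consisting of a system and a quantifier-free $\mathcal L$-formula in $(p,x)$. Write $Z(p)$ for the set of regular solutions over $p$ that satisfy the formula. The condition $x\in Z(p)$ is quantifier-free in $\mathcal L$. On the reals, put $n_Z(p)=|Z(p)|\in\mathbb N\cup\{\infty\}$, and extend this function to $M$ by transfer.

Let ${}^*\mathbf R$ be a nonprincipal ultrapower of $\mathbf R$ over $\mathbb N$. Take a sufficiently saturated elementary extension $(M_1,M_0)$ of the pair $({}^*\mathbf R,\mathbf R)$. Then $\mathbf R\prec M_0\prec M_1$. The standard part map is definable in the pair, so $M_0$ is a section of its convex hull $O$ in $M_1$. We can arrange that $M_0$ is $\mathfrak c^+$-saturated and elementarily extends any given $M$.

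We work in $M_0$. A subscript $1$ indicates computation in $M_1$.

### Counting solutions

**Lemma 7.1.** *If $b\notin\operatorname{cl}(p)$, then $n_Z(p,\cdot)$ is constant near $b$.*

*Proof.* Let $t\in O$ with $\operatorname{st}t=b$. We claim that $\operatorname{cl}_1(p,t)\subseteq O$.

Let $x\in\operatorname{cl}_1(p,t)$. Configurations in $M_0$ are configurations in $M_1$, so $\operatorname{rk}_1(p)\le\operatorname{rk}(p)$. By Proposition 6.2, there is a configuration $B=(K,\nu)$ in $M_1$ containing $p,t,x$ with
$$\delta(B)\le\operatorname{rk}(p)+1=\operatorname{rk}(p,b).$$
The configuration $\bar B$ of Proposition 5.3 lies in $M_0$ and contains $p,b$. Hence $\delta(\bar B)\ge\operatorname{rk}(p,b)\ge\delta(B)$. The sum in (7) is therefore zero, which forces $K\subseteq O$. This proves the claim.

By Fact 3.1, $\operatorname{st}$ is an $\mathcal S$-elementary embedding of $\operatorname{cl}_1(p,t)$ in $M_0$. It commutes with $L^{(j)}$ at infinite points by the mean value theorem. It does so at all other points because $L^{(j)}$ is $\mathcal S$-definable on each $(-\infty,n)$. So it is an $\mathcal L$-embedding, and it maps $Z_1(p,t)$ injectively into $Z(p,b)$.

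This map is onto. By the implicit function theorem, each $x_0\in Z(p,b)$ is the standard part of a regular solution $x$ over $(p,t)$. The embedding shows that $x$ satisfies the formula of $Z$.

Now consider the following first-order assertion about the pair:

> For all $p,b$ in the smaller field: if $\operatorname{st}$ maps $Z_1(p,t)$ bijectively onto $Z(p,b)$ whenever $\operatorname{st}t=b$, then $n_Z(p,\cdot)$ is constant near $b$.

It holds in $({}^*\mathbf R,\mathbf R)$. Indeed, taking $t=b$ shows that $Z(p,b)$ gains no points in the ultrapower, so it is finite. Its size then equals $n_Z(p,t)$ for all $t$ infinitely close to $b$, and hence on a real neighbourhood of $b$. So the assertion holds in $(M_1,M_0)$, which proves the lemma. ∎

**Lemma 7.2.** *For every finite tuple $p$, all sets $Z(p)$ are finite and $|\operatorname{cl}(p)|=\mathfrak c$. Each one-variable function $n_Z(p,\cdot)$ is constant on the intervals complementary to some finite subset of $\operatorname{cl}(p)$.*

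*Proof.* By saturation, a definable subset of $M_0^n$ of size at most $\mathfrak c$ is finite. So the first two assertions are equivalent, by Proposition 6.2(2). They hold for the empty tuple.

Assume they hold for $p$. By Lemma 7.1, the definable set where $n_Z(p,\cdot)$ is not locally constant lies in $\operatorname{cl}(p)$. It is therefore finite. By transfer, the function is constant on each complementary interval. Each such interval contains a point of $\operatorname{cl}(p)$. For $t\in\operatorname{cl}(p)$, the set $Z(p,t)$ has its coordinates in $\operatorname{cl}(p)$ and so is finite. Hence $Z(p,b)$ is finite for all $b$, which completes the induction on the length of $p$. ∎

**Lemma 7.3.** *Let $\sigma:\operatorname{cl}(p)\to\operatorname{cl}(q)$ be an $\mathcal L$-isomorphism with $\sigma p=q$. Let $a\notin\operatorname{cl}(p)$, and let $b$ realize the image under $\sigma$ of its cut. Then there is an $\mathcal L$-isomorphism $\operatorname{cl}(p,a)\to\operatorname{cl}(q,b)$ sending $(p,a)$ to $(q,b)$.*

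*Proof.* Fix $Z$. By Lemma 7.2, there is an interval around $a$, with endpoints in $\operatorname{cl}(p)\cup\{\pm\infty\}$, such that $n_Z(p,\cdot)$ is constant on it and $n_Z(q,\cdot)$ is constant on the corresponding interval around $b$. For $t\in\operatorname{cl}(p)$ in the first interval, $\sigma$ maps $Z(p,t)$ onto $Z(q,\sigma t)$. Hence $n_Z(p,a)=n_Z(q,b)$ for every $Z$.

By Proposition 6.2(2), the quantifier-free diagram of $\operatorname{cl}(p,a)$ is therefore finitely satisfiable with $(q,b)$ in place of $(p,a)$. Saturation gives an embedding of $\operatorname{cl}(p,a)$ in $M_0$ sending $(p,a)$ to $(q,b)$. For each system, it maps the regular solutions over $(p,a)$ into those over $(q,b)$. These finite sets have the same size, so it maps onto them. Its image is thus exactly $\operatorname{cl}(q,b)$. ∎

### Proof of $(\mathrm O_{\alpha+1})$

By Lemma 7.3 and saturation, the pairs $(p,q)$ admitting such an isomorphism form a back-and-forth system. Hence the $\mathcal L$-type over $p$ of any $a\notin\operatorname{cl}(p)$ is determined by its cut over $\operatorname{cl}(p)$.

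Take $p$ empty, so that $\operatorname{cl}(p)=\mathbb R$. Membership in a definable set $X\subseteq\mathbb R$ is then constant on small one-sided neighbourhoods of each point of $[-\infty,\infty]$. By compactness, $X$ has finite boundary. **Thus $\mathcal S_{\alpha+1}$ is o-minimal.**

Elements of $\operatorname{cl}(p)$ lie in finite $p$-definable sets, so they are definable over $p$. Any other element shares its cut, and hence its type, with a different element. Therefore
$$\operatorname{cl}\text{ is the }\mathcal S_{\alpha+1}\text{-closure, and }\operatorname{rk}\text{ is the }\mathcal S_{\alpha+1}\text{-dimension.}\tag{9}$$

For model completeness, let $N\subseteq N'$ be models of the $\mathcal L$-theory. We show by induction on length that every tuple from $N$ has the same type in both. Suppose $p$ does. Each system then has the same finite number of regular solutions over $p$ in both models, and hence the same solutions.

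By (9) and Proposition 6.2(2), the value at $p$ of a definable function is a coordinate of one of these solutions. The type of $p$ specifies the system, the coordinate, and the position of the solution in lexicographic order. So definable functions take the same values at $p$ in both models. By o-minimality, $(p,a)$ has the same type in both for every $a\in N$.

Finally, by $(\mathrm O_\alpha)$, an embedding of models in the language of Theorem A is an $\mathcal L$-embedding. This proves $(\mathrm O_{\alpha+1})$.

### Proof of $(\mathrm G_{\alpha+1})$

Let $f$ be $\mathcal S_{\alpha+1}$-definable and $y$ infinite. By (9) and Proposition 6.2, some configuration with $\delta=1$ contains $y$ and $f(y)$. By Corollary 5.4, it meets only one $(\alpha+1)$-class. Hence $|f(y)|\le E^{[k]}(y)$ for some $k$. By o-minimality, this inequality holds for all large real arguments.

### Proof of $(\mathrm I_{\alpha+1})$

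Suppose $\alpha+1<\theta$. Let $\xi$ be an $(\alpha+1)$-family, consisting of jets of functions $\varphi_i$, of orders $N_i$, at points $y_i$. Let $F\subseteq O':=O^-_{\alpha+1}(y_1)$ be $\mathcal S_{\alpha+1}$-closed. These hypotheses and the desired conclusion are unchanged by elementary extension, so we may work in $M_0$.

By $(\mathrm G_{\alpha+1})$, the ring $O'$ is $\mathcal S_{\alpha+1}$-convex. Enlarge $F$ to a section of $O'$ for $\mathcal S_{\alpha+1}$. By Fact 3.1 it is also a section for $\mathcal S$, so Proposition 5.3 applies to $O'$ and $F$.

Let $a$ be a finite tuple from $F$. Choose a configuration $B$ containing $a,\xi$ with $\delta(B)=\operatorname{rk}(a,\xi)$. The points $y_{i,h}=L^{[h]}(y_i)$, for $h\in\mathbb N$, lie outside $O'$ and satisfy
$$L_{\alpha+1}(y_{i,h})=L_{\alpha+1}(y_i)-h.$$
By separation and Lemma 3.2, they lie in pairwise distinct $\alpha$-classes. Choose $k$ such that, for every $i$, the $\alpha$-class $C_i$ of $y_{i,k}$ contains no marked point of $B$.

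Fix $r>\max N_i$. For $h=0,\dots,k-1$ in turn, and for each $i$ with $\nu(y_{i,h})<r$, adjoin the values $L^{(j)}(y_{i,h})$ with $\nu(y_{i,h})\le j<r$, and raise $\nu(y_{i,h})$ to $r$. At each step, $y_{i,h}$ is already in the field, and the dimension grows by at most the increase of $\nu$. So the resulting configuration $B'=(K',\nu')$ has $\delta(B')\le\delta(B)$. Also $\nu'(C_i)=0$.

By the chain rule, $K'$ contains the jet of order $N_i$ of $\varphi_i\circ E^{[k]}$ at $y_{i,k}$. This jet is $(\alpha+1)$-slow, since $E^{[k]}(E_{\alpha+1}(s))=E_{\alpha+1}(s+k)$. By Lemma 3.3(1) it is $\alpha$-slow, so Lemma 5.1 gives $w_{C_i}(K')\ge N_i+1$.

The configuration $\overline{B'}$ contains $a$. Thus (7) and Proposition 6.2 give
$$\operatorname{rk}(a,\xi)\ \ge\ \delta(B')\ \ge\ \delta(\overline{B'})+\sum_i(N_i+1)\ \ge\ \operatorname{rk}(a)+\sum_i(N_i+1).$$
Since $a$ was arbitrary, (9) shows that $\xi$ is $\mathcal S_{\alpha+1}$-independent over $F$.

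This completes the induction and proves Theorem A. ∎
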